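\documentclass[a4paper]{amsart}

\usepackage[top=1in, bottom=1.25in, left=1.2in, right=1.2in]{geometry}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\sfv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\numberwithin{equation}{section}

\begin{document}

\title[KPZ exponents and the cubic law for RWRE]{Kardar-Parisi-Zhang exponents and the cubic law for random walks in general random environments}
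\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quenched large deviations of a nearest neighbor walk in a $1+1$ dimensional i.i.d.\ space-time environment. The law of the environment is any uniformly elliptic, non-constant law, and the disorder is not scaled to zero. We prove that the Lyapunov exponents of small fractional moments of the quenched moment generating function lie between two local averages of the quenched free energy. As a consequence, Kardar's cubic law and the KPZ exponents $1/3$ and $2/3$ hold up to constant factors after integration over any interval of tilts. Neither solvability nor curvature of the rate function is assumed. At each tilt of finite nonzero curvature we also obtain the upper tail exponent $3/2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega=\{B_{i,j}: i\in\Z_{\geq0},\, j\in\Z\}$ be i.i.d.\ random variables, with law $\P$ and expectation $\E$, such that for some $\kappa>0$
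\begin{equation}\label{eq:ass}
\kappa\leq B_{i,j}\leq 1-\kappa,\qquad \Var B_{i,j}>0 .
\end{equation}
This is the only assumption in the paper. Given $\omega$, the random walk in random environment (RWRE) starts from $S_0=0$ and moves according to
\[
\bP^\omega(S_{i+1}=S_i+1\mid S_i)=B_{i,S_i},\qquad \bP^\omega(S_{i+1}=S_i-1\mid S_i)=1-B_{i,S_i}.
\]
At an atypical velocity $v$, the probability $\bP^\omega(S_N\geq vN)$ decays exponentially at a deterministic rate \cite{RASY}, which in general differs from the averaged rate \cite{YZ}. The random correction to this decay is expected to belong to the Kardar-Parisi-Zhang (KPZ) class for every law satisfying \eqref{eq:ass}. It should have size $N^{1/3}$ and Tracy-Widom statistics, and the conditioned walk should wander on the scale $N^{2/3}$. See \cite{GRSZ} for a version of the conjecture and \cite{BHL} for numerical work.

For Beta distributed $B_{i,j}$ the model is exactly solvable. The Tracy-Widom limit was found in \cite{BC} and extended in \cite{Kor}, and the wandering exponent was obtained in \cite{BRS}. For other laws, KPZ behavior has been proved in degenerate scalings. Corwin and Gu \cite{CG} send the strength of the disorder to zero and obtain the stochastic heat equation (SHE). The papers \cite{DDP,Par} obtain the SHE at fixed disorder when the velocity approaches its typical value, and \cite{GRSZ} obtains the Tracy-Widom law when it approaches its maximal value.

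When both the law and the velocity are fixed, the standard methods for polymer models give an upper bound of order $N/\log N$ on the variance \cite{AZ}, and polynomial lower bounds under a curvature hypothesis \cite{NP}. There has been recent progress at zero temperature. Regularity of the limit shape is proved in \cite{OAI,JRS}, and the preprints \cite{BYZ} announce KPZ universality for last and first passage percolation. We have not had access to \cite{BYZ} and use nothing from these works.

Our approach goes through fractional moments. Let $X_N$ be the number of $+1$ steps that the walk makes before its $N$-th $-1$ step. Tail probabilities of $X$ and of $S$ are the same objects, since for integers $y\geq1$
\[
\{X_N\geq y\}=\{S_{N+y-1}\geq y-N+1\}.
\]
For a \emph{tilt} $\theta$ in $(0,\theta_*)$, where $\theta_*=\E\log(1/B_{0,0})$, define
\[
Z_N(\theta)=\bE^\omega e^{\theta X_N},\qquad d\bP^{\omega,\theta}=\frac{e^{\theta X_N}}{Z_N(\theta)}\,d\bP^\omega .
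\]
For $\theta>\theta_*$ the expectation is infinite. Positive tilts describe velocities above the typical one, and the other side is covered by applying our results to $-S$. The quenched free energy and the moment Lyapunov exponents are
\[
\Lambda(\theta)=\lim_{N\to\infty}\frac1N\log Z_N(\theta)\quad\text{a.s.},\qquad \Gamma(n,\theta)=\lim_{N\to\infty}\frac1N\log\E Z_N(\theta)^n ,
\]
where $n>0$ is a small real number. The existence of both limits is included in the proofs below. The function $\Lambda$ is convex, and its Legendre transform is the quenched rate function of $X_N/N$.

For the SHE started from $e^{\theta x}$, the analogous quantities are explicit. One has $\Lambda(\theta)=\frac{\theta^2}2-\frac1{24}$, and Kardar's cubic law \cite{Kar}, proved for fractional $n$ in \cite{DT,GL}, reads
\begin{equation}\label{eq:kardar}
\Gamma(n,\theta)=\frac{n\theta^2}{2}+\frac{n^3-n}{24}=\int_{\theta-n/2}^{\theta+n/2}\Lambda(\theta')\,d\theta' .
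\end{equation}
The term $n^3$ is what produces the exponent $1/3$, because $n^3N$ is of order one when $n=N^{-1/3}$.

\subsection{Main result}
We show that the integral form of \eqref{eq:kardar} holds, as a pair of inequalities, for every environment. Throughout, $\Theta\subset(0,\theta_*)$ is a compact interval of positive length. Constants depend only on $\Theta$ and the law of $B_{0,0}$, and $f\asymp g$ means $cg\leq f\leq Cg$ with $0<c\leq C<\infty$.

\begin{thm}\label{t:mom}
There are $c_0,C_0,n_0>0$ such that for all $\theta\in\Theta$ and $0<n\leq n_0$,
\begin{equation}\label{eq:main}
\frac1{2c_0}\int_{\theta-c_0n}^{\theta+c_0n}\Lambda(\theta')\,d\theta'\ \leq\ \Gamma(n,\theta)\ \leq\ \frac1{2C_0}\int_{\theta-C_0n}^{\theta+C_0n}\Lambda(\theta')\,d\theta' .
\end{equation}
\end{thm}

Thus $\Gamma-n\Lambda$ is governed by the second difference
\[
J_\theta(h)=\Lambda(\theta+h)+\Lambda(\theta-h)-2\Lambda(\theta).
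\]
The order of $J_\theta(h)$ at a given $\theta$ is unknown, but its integral over $\theta$ is of order $h^2$ for any strictly convex function. This leads to KPZ exponents that need no hypothesis on $\Lambda$.

\begin{thm}\label{t:exp}
For all small $n>0$ and all large $N$,
\begin{gather}
\int_\Theta\big(\Gamma(n,\theta)-n\Lambda(\theta)\big)\,d\theta\asymp n^3,\label{eq:cubic}\\
\int_\Theta\big(\Var\log Z_N(\theta)\big)^{3/2}\,d\theta\asymp N,\qquad \int_\Theta\E\big|\log Z_N(\theta)-N\Lambda(\theta)\big|^3\,d\theta\asymp N,\label{eq:chi}\\
\int_\Theta\Big(\E\,\bE^{\omega,\theta}\big|X_N-N\Lambda'(\theta)\big|\Big)^{3/2}\,d\theta\asymp N.\label{eq:xi}
\end{gather}
\end{thm}

In words, the free energy fluctuates on the scale $N^{1/3}$ in $L^3(d\theta)$, and the tilted walk wanders on the scale $N^{2/3}$ in $L^{3/2}(d\theta)$. Our last theorem concerns a single tilt. Its final part deals with the quenched tail probabilities themselves.

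\begin{thm}\label{t:fix}
(i) There is $c>0$ such that $J_\theta(h)\geq ch^3$ for all $\theta\in\Theta$ and all small $h>0$.

(ii) Suppose that $\Lambda(\theta+h)-\Lambda(\theta)-uh\asymp h^2$ as $h\to0$, for some $\theta\in(0,\theta_*)$ and $u\in\R$. This holds if $0<\Lambda''(\theta)<\infty$. Then, with constants that may also depend on $\theta$, for $x_0\leq x\leq \eps_0N^{2/3}$,
\begin{equation}\label{eq:tail1}
e^{-Cx^{3/2}}\leq\P\big(\log Z_N(\theta)\geq N\Lambda(\theta)+xN^{1/3}\big)\leq e^{-cx^{3/2}} .
\end{equation}
Moreover, with $\I=\theta u-\Lambda(\theta)$, for $0<\eps\leq\eps_0$ and $N\geq N_0(\eps)$,
\begin{equation}\label{eq:tail2}
e^{-C\eps^{3/2}N}\leq\P\big(\log\bP^\omega(X_N\geq uN)\geq -N\I+\eps N\big)\leq e^{-c\eps^{3/2}N}.
\end{equation}
\end{thm}

Part (i) implies that the quenched rate function has a locally $\frac12$-H\"older derivative on the range of velocities that corresponds to $(0,\theta_*)$. The exponent $3/2$ in part (ii) is that of the upper tail of the Tracy-Widom laws.

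\begin{rem}
We do not prove convergence to a Tracy-Widom law. Nor can we remove the integral over $\theta$ from Theorem~\ref{t:exp}, because we do not know that $\Lambda''$ is bounded above and below. The estimates behind that theorem, collected in Lemma~\ref{l:fin}, do hold at every tilt.
\end{rem}

\vskip 3mm
Here is an outline of the proof. Start two walks at distance $k$ and move them one unit further apart. This can be done by inserting a layer of fresh environment along the interface that separates the mass coming from the two starting points. The interface depends only on the past, so the insertion does not change the law of the environment. The effect of the insertion is exactly a sum of Jensen gaps, and this sum is comparable to the probability that two tilted walks meet (Lemma~\ref{l:spread}). Two $n$-th moments therefore attract each other with a force of order $n^2$. On the event that the walks do not meet, they do no better than independent copies (Lemma~\ref{l:bk}). Together these facts give two inequalities between $\Gamma(2n,\cdot)$ and $\Gamma(n,\cdot)$, and iterating them down to $n=0$ yields \eqref{eq:main}.

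Several ingredients have precedents. Monotonicity under spreading of the initial set is Liggett's theorem for the one-dimensional contact process \cite[Theorem VI.1.9]{Lig}, which suggested the coupling. The interface is the polymer competition interface of \cite{GRSY}; see \cite{FP} for zero temperature. Exact identities that link covariances to the geometry of paths are known for solvable models \cite{BCS,GQ}. Lemma~\ref{l:bk} is a fractional moment version of the van den Berg-Kesten inequality \cite{BK}, and inequalities of this type for solvable polymers appear in \cite{GHZ}. The relation between the $n$-th and $2n$-th moments imitates the bound states of the Bethe ansatz \cite{Kar}. We also use the coarse graining of \cite{CV} and the variance lower bound of \cite{NP}.

\section{Proof of Theorem~\ref{t:mom}: fusion of two moments}\label{s:mom}

We deduce the theorem from three lemmas, whose proofs occupy the rest of the section. Until Lemma~\ref{l:fin} has been proved, $\Lambda(\theta)$ stands for $\lim_{n\downarrow0}\Gamma(n,\theta)/n$. That lemma identifies it with the almost sure limit.

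Record the walk by the site $z=(x,t)$, where $x$ and $t$ count its $+1$ and $-1$ steps. From $z$ it moves \emph{right} to $z+e_1$ with probability $p_z$ and \emph{up} to $z+e_2$ with probability $q_z=1-p_z$. The $p_z$ are i.i.d.\ copies of $B_{0,0}$, and we extend them to all $z\in\Z\times\Z_{\geq0}$. The sites with second coordinate $t$ form \emph{row} $t$, and $X_t$ is the column at which the walk enters row $t$. For fixed $N$ and $\theta$, and $z$ in rows $0,\ldots,N$, put
\[
g(z)=\bE^\omega_z e^{\theta X_N},\qquad Z(x)=e^{-\theta x}g(x,0),\qquad F(x)=\log Z(x).
\]
The sequence $Z(x)$ is stationary, and $Z(0)=Z_N(\theta)\geq1$. By Lemma~\ref{l:elem}, for $z$ below row $N$,
\begin{equation}\label{eq:g}
g(z)=p_zg(z+e_1)+q_zg(z+e_2),\qquad g(z+e_2)\leq g(z)\leq g(z+e_1)\leq\kappa^{-1}g(z).
\end{equation}
Since $e^{-\theta}\geq\kappa$, it follows that $|F(x+1)-F(x)|\leq\log(1/\kappa)$. The tilted walk is the Markov chain that steps right with probability $p_zg(z+e_1)/g(z)\geq\kappa$ and stops on entering row $N$. For $k\geq1$, let $\pi_k=\pi_k(\omega)$ be the probability that two independent tilted walks from $(0,0)$ and $(k,0)$ \emph{meet}, that is, share a site below row $N$.

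All tilts below lie in a fixed compact neighborhood of $\Theta$ in $(0,\theta_*)$. All exponents are so small that Lemma~\ref{l:elem} applies to them on this neighborhood. Both conditions are met by decreasing $n_0$ finitely many times.

\begin{lem}\label{l:spread}
Uniformly in $N\geq1$, $k\geq1$, $\theta$, and small nonzero real numbers $a,b$,
\[
\frac{\E\big[Z(0)^aZ(k)^b\big]-\E\big[Z(0)^aZ(k+1)^b\big]}{ab}\asymp\E\big[Z(0)^aZ(k)^b\,\pi_k\big].
\]
\end{lem}

\begin{lem}\label{l:bk}
Let $X$ and $X'$ be independent untilted walks in the same environment, started from $(0,0)$ and $(k,0)$. For tilts $\theta_1,\theta_2$ set
\[
D=\bE^\omega\big[e^{\theta_1X_N+\theta_2(X'_N-k)};\ \text{the walks do not meet}\big].
\]
Then $\E D^n\leq\E Z_N(\theta_1)^n\;\E Z_N(\theta_2)^n$ for $0<n\leq1$.
\end{lem}

When $\theta_1=\theta_2=\theta$ we have $D=Z(0)Z(k)(1-\pi_k)$.

\begin{lem}\label{l:meet}
For fixed $k$ and $\theta$, we have $\E\pi_k\to1$ as $N\to\infty$.
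\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:mom}]
We first show that there are $c_0,C_0>0$ such that, for small $n$ and $\theta$ in a neighborhood of $\Theta$,
\begin{equation}\label{eq:fusion}
\Gamma(n,\theta+c_0n)+\Gamma(n,\theta-c_0n)\leq\Gamma(2n,\theta)\leq\Gamma(n,\theta+C_0n)+\Gamma(n,\theta-C_0n).
\end{equation}
Write $M_N(k)=\E[(Z(0)Z(k))^n]$, so that $M_N(-k)=M_N(k)$ and $M_N(0)=\E Z_N(\theta)^{2n}$.

\smallskip
\noindent{\bf Upper bound in \eqref{eq:fusion}.} By Lemma~\ref{l:spread}, $\pi_k\leq1$ and $Z(1)\geq\kappa Z(0)$, there is $C_0$ such that
\begin{equation}\label{eq:slow}
M_N(k)\geq\kappa\, e^{-C_0n^2k/2}M_N(0),\qquad k\geq0 .
\end{equation}
Put $\delta=C_0n$ and suppose that the upper bound fails. By convexity, $2\Gamma(n,\theta)<\Gamma(2n,\theta)$. By continuity, we can choose $\eta>0$ so that $\theta_1=\theta+\delta+\eta$ and $\theta_2=\theta-\delta$ satisfy
\[
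\Gamma(n,\theta_1)+\Gamma(n,\theta_2)\leq\Gamma(2n,\theta).
\]
Let $D_t(x,y)$ be the probability that untilted walks from $(0,0)$ and $(k,0)$ share no site below row $t$ and enter that row at $x<y$. If they meet in row $t$, they first do so at $(y,t)$. Hence
\[
Z(0)Z(k)\pi_k=e^{-\theta k}\sum_{t<N}\ \sum_{0\leq x<y}D_t(x,y)\cdot p_{(x,t)}\cdots p_{(y-1,t)}\cdot g(y,t)^2 .
\]
The three factors in each term are independent. By Lemmas~\ref{l:bk} and \ref{l:elem},
\[
\E D_t(x,y)^n\leq e^{-n\theta_1x-n\theta_2(y-k)}e^{t\Gamma(2n,\theta)},\qquad \E g(y,t)^{2n}\leq e^{2n\theta y}e^{(N-t)\Gamma(2n,\theta)} .
\]
We now use $(\sum a_i)^n\leq\sum a_i^n$. The sum over $x$ is controlled by a geometric series because $\E(p_ze^{\theta_1})^n<1$, and the remaining dependence on $y$ is $e^{-n\eta y}$. Applying Lemma~\ref{l:bk} to the pairs that do not meet, we obtain
\[
M_N(k)\leq e^{2N\Gamma(n,\theta)}+C'Ne^{-n\delta k}e^{N\Gamma(2n,\theta)},
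\]
where $C'$ does not depend on $N$ or $k$. Take $k=\lceil\eps N\rceil$, compare with \eqref{eq:slow}, and let $N\to\infty$:
\[
\Gamma(2n,\theta)-\tfrac12C_0n^2\eps\leq\max\big\{2\Gamma(n,\theta),\ \Gamma(2n,\theta)-C_0n^2\eps\big\}.
\]
This is false for small $\eps>0$.

\smallskip
\noindent{\bf Lower bound in \eqref{eq:fusion}.} Fix $k\geq1$. By the Cauchy-Schwarz inequality and Lemma~\ref{l:bk} with exponent $2n$,
\[
\E\big[(Z(0)Z(k))^n;\ \pi_k\leq\tfrac12\big]\leq2\,\E\big[D^n;\ \pi_k\leq\tfrac12\big]\leq2\,\P(\pi_k\leq\tfrac12)^{1/2}M_N(0).
\]
By Lemma~\ref{l:meet} this is $o(M_N(0))$ as $N\to\infty$. Lemma~\ref{l:spread} then gives, for some $c_0>0$,
\[
M_N(k+1)\leq(1-c_0n^2)M_N(k)+o(M_N(0)).
\]
Since $M_N(1)\leq M_N(0)$, we conclude that
\begin{equation}\label{eq:fast}
\limsup_{N\to\infty}\frac{M_N(k)}{M_N(0)}\leq2e^{-c_0n^2|k|},\qquad k\in\Z .
\end{equation}

Let $Q_s(x,y)=\bP^\omega_{(x,0)}(X_s\geq y)$ and $r_s(y)=\E Q_s(0,y)^n$. Fix $s\geq1$ and $y_1,y_2\geq0$, and set $k=y_1-y_2$ and $N=s+T$. As $g(\cdot,s)$ is nondecreasing,
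\[
g(0,0)\,g(k,0)\geq Q_s(0,y_1)\,Q_s(k,y_1)\,g(y_1,s)^2 .
\]
The last factor is independent of the first two. These two are nondecreasing functions of the $p_z$, so the Harris inequality gives
\[
M_{s+T}(k)\geq e^{n\theta(y_1+y_2)}r_s(y_1)\,r_s(y_2)\,M_T(0).
\]
By the definition of $\Gamma$, we have $\liminf_{T\to\infty} M_{s+T}(0)/M_T(0)\leq e^{s\Gamma(2n,\theta)}$. With $\delta=c_0n$, \eqref{eq:fast} therefore yields
\[
e^{n(\theta+\delta)y_1}r_s(y_1)\cdot e^{n(\theta-\delta)y_2}r_s(y_2)\leq2e^{s\Gamma(2n,\theta)}\qquad\text{for all }y_1,y_2\geq0 .
\]
Now use $\E Z_s(\theta')^n\leq\sum_{y\geq0}e^{n\theta'y}r_s(y)$. For every small $\eta>0$ we get
\[
\E Z_s(\theta+\delta-\eta)^n\;\E Z_s(\theta-\delta-\eta)^n\leq2(1-e^{-n\eta})^{-2}e^{s\Gamma(2n,\theta)} .
\]
Letting $s\to\infty$ and then $\eta\to0$ proves the lower bound.

\smallskip
\noindent{\bf Iteration.} Apply the upper bound in \eqref{eq:fusion} $m$ times. It shows that $\Gamma(n,\theta)/n$ is at most the average of $\Gamma(2^{-m}n,\theta')/(2^{-m}n)$ over the $2^m$ points
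\[
\theta'=\theta+C_0n\big(\pm2^{-1}\pm\cdots\pm2^{-m}\big).
\]
As $m\to\infty$ these points equidistribute in $[\theta-C_0n,\theta+C_0n]$, and the function being averaged converges uniformly to $\Lambda$. This is the upper bound in \eqref{eq:main}. The lower bound follows in the same way.
\end{proof}

\subsection{Proofs of Lemmas~\ref{l:spread}, \ref{l:bk} and \ref{l:meet}}

\begin{proof}[Proof of Lemma~\ref{l:spread}]
Let $\phi$ satisfy $\phi''(u)=-u^{a+b-2}$ on $(0,\infty)$. Fix $s>0$ and put $V=Z(0)+sZ(k)$. Steps 1--4 prove that, uniformly in $s$,
\begin{equation}\label{eq:claim}
\E\phi\big(Z(0)+sZ(k+1)\big)-\E\phi(V)\asymp\E\big[V^{a+b-2}\,sZ(0)Z(k)\,\pi_k\big].
\end{equation}

\smallskip
\noindent{\bf Step 1: a gap in the mass profile.} Place mass $1$ at $(0,0)$ and mass $\sigma=se^{-\theta k}$ at $(k,0)$. At each site $z$ below row $N$, a fraction $p_z$ of the mass moves right and the rest moves up. Let $\sfh_z$ and $\sfv_z$ be the masses that enter $z$ from the left and from below. The initial masses count as entering from below. Put
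\[
\alpha_z=\frac{\sfh_z}{\sfh_z+\sfv_z},\qquad \beta_z=\frac{\sfv_z}{\sfh_z+\sfv_z},\qquad \tilde g(z)=e^{-\theta}g(z+e_1).
\]
Then $\kappa\leq\tilde g/g\leq\kappa^{-1}$, and $\tilde g=g$ on row $N$. For $z=(x,t)$ with $x\geq k$ and $t<N$, let
\[
A_z=\sum_{y<x}\sfv_{(y,t+1)}\,g(y,t+1),\qquad R_z=\sum_{y>x}\sfv_{(y,t)}\,g(y,t),
\]
and let $\tilde R_z$ be $R_z$ with $\tilde g$ in place of $g$. By \eqref{eq:g}, $V=A_z+(\sfh_z+\sfv_z)g(z)+R_z$. We define
\begin{align*}
V_z&=A_z+\sfh_zg(z)+\sfv_z\tilde g(z)+\tilde R_z,\\
V_z'&=A_z+(\sfh_z+\sfv_z)g(z)+\tilde R_z,\\
V_z''&=A_z+(\sfh_z+\sfv_z)\tilde g(z)+\tilde R_z,
\end{align*}
and we set $V_z=V$ on row $N$. Thus $V_z$ is the value obtained when the mass still waiting to enter row $t$ is displaced by one column. All three quantities lie in $[\kappa V,\kappa^{-1}V]$, and
\[
V_{(k,0)}=Z(0)+sZ(k+1),\qquad V_z=\alpha_zV_z'+\beta_zV_z'',\qquad V_z'=V_{z+e_1}.
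\]
The last identity is \eqref{eq:g} at $z$.

Let $\mathcal F_z$ be generated by the weights below row $t$ and those in row $t$ strictly to the left of $z$. We claim that $V_z''$ and $V_{z+e_2}$ have the same conditional law given $\mathcal F_z$. Indeed,
\[
V_{z+e_2}=A_z+\sum_{y\geq x}\sfv_{(y,t+1)}\,\tilde g(y,t+1),
\]
where the masses in the sum are produced by the weights $(p_{(y,t)})_{y\geq x}$. Expanding $V''_z$ along row $t$ by \eqref{eq:g} gives the same expression with $(p_{(y+1,t)})_{y\geq x}$ in their place. Both sequences are i.i.d.\ and independent of $\mathcal F_z$ and of the higher rows, and $A_z$ involves neither. This proves the claim.

\smallskip
\noindent{\bf Step 2: moving the gap.} Given the environment, let $(\zeta_i)$ be the Markov chain that starts at $(k,0)$, steps right with probability $\alpha_z$ and up with probability $\beta_z$, and stops on row $N$. Let $\varrho_z$ be the probability that it visits $z$. The variables $\varrho_z,\sfh_z,\sfv_z$ are $\mathcal F_z$-measurable. By Step 1, and averaging over the chain as well as the environment,
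\[
\E\phi(V_{\zeta_i})-\E\phi(V_{\zeta_{i+1}})=\sum_{z=(x,t):\ x+t=k+i,\ t<N}\E[\varrho_zG_z],
\]
where
\[
G_z=\phi(V_z)-\alpha_z\phi(V_z')-\beta_z\phi(V_z'')\geq0 .
\]
The chain either reaches row $N$ or runs to infinity along a lower row. In the second case $\sfv_zg(z)+R_z$ is the tail of a convergent series. In both cases $V_{\zeta_i}\to V$. Since $|\phi(V_z)-\phi(V)|\leq CV^{a+b}$, dominated convergence shows that the left side of \eqref{eq:claim} equals $\sum_z\E[\varrho_zG_z]$.

\smallskip
\noindent{\bf Step 3: size of a Jensen gap.} By Taylor's formula,
\[
G_z\asymp V^{a+b-2}\alpha_z\beta_z(V_z'-V_z'')^2=V^{a+b-2}\,\sfh_z\sfv_z\,\big(g(z)-\tilde g(z)\big)^2 .
\]
We integrate over $p_z$ alone. This variable does not affect $\varrho_z$, $\sfh_z$, $\sfv_z$, $g(z+e_1)$ or $g(z+e_2)$, and it changes $g(z)$ and $V$ by at most a factor $\kappa^{-1}$. With $d=1-g(z+e_2)/g(z+e_1)$ we have
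\[
g(z)-\tilde g(z)=g(z+e_1)\big(1-e^{-\theta}-q_zd\big).
\]
The last factor is bounded, and for every real number $d$,
\[
\E\big(1-e^{-\theta}-q_zd\big)^2\geq(1-e^{-\theta})^2\,\frac{\Var q_z}{\E q_z^2}.
\]
The right side is bounded below because $\theta$ stays away from $0$ and the environment is not constant. Therefore
\begin{equation}\label{eq:gap}
\E[\varrho_zG_z]\asymp\E\big[V^{a+b-2}\varrho_z\sfh_z\sfv_z\,g(z)^2\big].
\end{equation}

\smallskip
\noindent{\bf Step 4: the meeting probability.} Let $m(z)$ be the total probability weight of the pairs of paths from $(0,0)$ and $(k,0)$ to $z$ that have only $z$ in common. We show that
\begin{equation}\label{eq:rho}
\varrho_z\sfh_z\sfv_z=\sigma\, m(z).
\end{equation}
If $\sfv_z=0$, both sides vanish. Otherwise, let every site in columns $x\geq0$ independently choose a parent: its left neighbor with probability $\alpha$ and its lower neighbor with probability $\beta$. Color the auxiliary sites $(y,-1)$ black for $y<k$ and white for $y\geq k$, and give every site the color of its parent. Every ancestral line ends at $(0,-1)$ or $(k,-1)$.

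By induction, on each antidiagonal the black sites lie to the northwest of the white ones. The sites with a black left neighbor and a white lower neighbor therefore form a path from $(k,0)$. This path steps right from a black site and up from a white one, so it has the law of $\zeta$. Hence $\varrho_z$ is the probability that the line from $z-e_1$ ends at $(0,-1)$ and the line from $z-e_2$ ends at $(k,-1)$.

Two such lines are disjoint, so their probabilities multiply. The product of the parent probabilities along a line telescopes. It equals the weight of the corresponding path to $z$ times $1/\sfh_z$ for the first line, and times $\sigma/\sfv_z$ for the second. By planarity every pair counted in $m(z)$ arises in this way, and \eqref{eq:rho} follows.

Decomposing at the first common site gives $\sigma\sum_zm(z)g(z)^2=sZ(0)Z(k)\pi_k$. With Step 2 and \eqref{eq:gap}, this proves \eqref{eq:claim}.

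\smallskip
\noindent{\bf Step 5: integration over $s$.} For $z_1,z_2\geq1$ let
\[
\psi_s(z_1,z_2)=\phi(z_1+sz_2)-\phi(z_1+s)-\phi(1+sz_2)+\phi(1+s)=-\int_1^{z_1}\!\!\int_1^{z_2}s(u+sw)^{a+b-2}\,dw\,du .
\]
As $Z(k)$ and $Z(k+1)$ have the same law, the left side of \eqref{eq:claim} equals
\[
\E\psi_s(Z(0),Z(k+1))-\E\psi_s(Z(0),Z(k)).
\]
Multiply \eqref{eq:claim} by $s^{-b-1}$ and integrate over $s>0$, using Tonelli's theorem and
\[
\int_0^\infty s^{-b}(u+sw)^{a+b-2}\,ds=\mathrm B\,u^{a-1}w^{b-1},\qquad \mathrm B=\int_0^\infty r^{-b}(1+r)^{a+b-2}\,dr<\infty .
\]
The function $\psi_s(z_1,z_2)$ becomes $-\mathrm B(z_1^a-1)(z_2^b-1)/(ab)$, and the right side of \eqref{eq:claim} becomes $\mathrm B\,\E[Z(0)^aZ(k)^b\pi_k]$. Dividing by $\mathrm B$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:bk}]
Let $p'$ be an independent copy of $p$. Let $\U$ be a finite subset of $\Z_{\geq0}\times\{0,\ldots,N-1\}$ that is closed under moving left or down in this strip. Define $D_\U$ like $D$, with two changes: the paths are only required to have no common site in $\U$, and the second path uses the weights $p'$ outside $\U$. Then $D_\varnothing$ is a product of two independent variables, distributed as $Z_N(\theta_1)$ and $Z_N(\theta_2)$.

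Suppose that $z\notin\U$ and that $\U\cup\{z\}$ is another such set. Remove from $D_\U$ the pairs in which both paths visit $z$. This decreases the sum and leaves an expression
\[
A_0+A_1p_z+A_2p'_z,
\]
whose coefficients do not depend on $p_z$ or $p_z'$. A path that visits $z$ never returns to $\U$, so its continuation is unconstrained. Hence $A_1$ and $A_2$ are nonnegative multiples of differences of the form $g(z+e_1)-g(z+e_2)$, and they are nonnegative by \eqref{eq:g}.

It follows that $A_1p_z+A_2p_z'$ is a convex combination of $(A_1+A_2)p_z$ and $(A_1+A_2)p'_z$. By concavity of the $n$-th power,
\[
\E D_\U^n\geq\E(A_0+A_1p_z+A_2p_z')^n\geq\E\big(A_0+(A_1+A_2)p_z\big)^n=\E D_{\U\cup\{z\}}^n .
\]
Thus $\E D_\U^n\leq\E D_\varnothing^n$ for every $\U$. Finally, $D_\U$ is at least the contribution to $D$ of the pairs that stay in $\U$ until they enter row $N$. This contribution increases to $D$ as $\U$ exhausts the strip.
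\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:meet}]
Run the two tilted walks with a common coin at each site. They are then independent until they meet and equal afterwards, and their entry columns satisfy $X_t\leq X'_t$. These columns are integrable, because $\eta\,\bE^{\omega,\theta}X_N\leq\log Z_N(\theta+\eta)$ by Jensen's inequality. By translation invariance, the gap $X'_t-X_t$ has mean $k$ when averaged over the environment.

If the walks enter row $t$ with gap $d$, they meet in that row with conditional probability at least $\kappa^d$. For each $t<N$ and $L\geq1$, the averaged probability that they have not met below row $t$ and enter it with gap at most $L$ is at least $\E(1-\pi_k)-k/L$. Summing over the row of the first meeting gives
\[
N\kappa^L\big(\E(1-\pi_k)-k/L\big)\leq1 .
\]
Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{t:exp}: from moments to fluctuations}

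We need a version of Theorem~\ref{t:mom} at finite $N$, and strict convexity of $\Lambda$. As before, we state the lemmas, prove the theorem, and then return to the lemmas. Write
\[
Y=Y_N(\theta)=\log Z_N(\theta)-N\Lambda(\theta).
\]
The function $J_\theta$ is convex and nondecreasing, so \eqref{eq:main} implies
\begin{equation}\label{eq:JG}
\tfrac n2J_\theta(c_0n/2)\leq\Gamma(n,\theta)-n\Lambda(\theta)\leq\tfrac n2J_\theta(C_0n).
\end{equation}

\begin{lem}\label{l:fin}
There are constants $c_1>0$ and $C_1,C\geq1$ such that the following holds for all $N\geq1$, $\theta\in\Theta$ and small $n>0$. With $H=nNJ_\theta(C_1n)$,
\begin{gather}
\tfrac12nNJ_\theta(c_1n)-C\log(2+H)\leq\log\E e^{nY}\leq H,\label{eq:pos}\\
\log\E e^{-nY}\leq C(1+H),\label{eq:neg}\\
\E\pi_k\leq e^{C(1+H)-n^2k}\quad\text{for all }k\geq1.\label{eq:pik}
\end{gather}
\end{lem}

Since $\Lambda$ is locally Lipschitz, $H\leq Cn^2N$. Taking $n$ of order $N^{-1/2}$ shows that $Y/\sqrt N$ has uniformly exponential tails. In particular $N^{-1}\log Z_N(\theta)\to\Lambda(\theta)$ almost surely, as promised in Section~\ref{s:mom}.

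\begin{lem}\label{l:strict}
The function $\Lambda$ is strictly convex on $(0,\theta_*)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
Let $\nu$ be the distributional second derivative of $\Lambda$. It is a locally finite measure that charges every open interval, and
\begin{equation}\label{eq:Jnu}
J_\theta(h)=\int\big(h-|\theta-\theta'|\big)_+\,\nu(d\theta').
\end{equation}
Hence $\int_\Theta J_\theta(h)\,d\theta\asymp h^2$ for small $h$, and \eqref{eq:cubic} follows from \eqref{eq:JG}.

\smallskip
\noindent{\bf Step 1: the local scale.} For large $N$ and $\theta$ in a neighborhood of $\Theta$, define $h(\theta)=h_N(\theta)$ by
\begin{equation}\label{eq:h}
N\,h(\theta)\,J_\theta(h(\theta))=1 .
\end{equation}
By Lemma~\ref{l:strict} the solution is unique and tends to $0$ uniformly as $N\to\infty$. By \eqref{eq:Jnu} we have $J_{\theta'}(h+|\theta-\theta'|)\geq J_\theta(h)$, so $h(\cdot)$ is $1$-Lipschitz. We claim that for any fixed interval $\Theta_0\subseteq\Theta$ of positive length,
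\begin{equation}\label{eq:h3}
\int_{\Theta_0}h(\theta)^{-3}\,d\theta\asymp N .
\end{equation}
By \eqref{eq:Jnu} and \eqref{eq:h}, the integral equals
\[
N\int\nu(d\theta')\int_{\Theta_0}\frac{(h(\theta)-|\theta-\theta'|)_+}{h(\theta)^2}\,d\theta .
\]
Write $d=|\theta-\theta'|$ and $h'=h(\theta')$. The numerator is at most $h'$, and where it is positive we have $h(\theta)\geq\max\{d,h'/2\}$. So the inner integral is at most $8$, and it vanishes unless $\theta'$ is close to $\Theta_0$. If $\theta'$ lies in the middle third of $\Theta_0$, the range $d\leq h'/4$ contributes at least $4/25$. This proves \eqref{eq:h3}.

\smallskip
\noindent{\bf Step 2: upper bounds.} Take $n=h(\theta)/C_1$ in Lemma~\ref{l:fin}. Then $H\leq1$, so $\E e^{n|Y|}\leq C$ and
\begin{equation}\label{eq:Y3}
(\Var Y)^{3/2}\leq\E|Y|^3\leq Ch(\theta)^{-3}.
\end{equation}
Let $u$ be a subgradient of $\Lambda$ at $\theta$ and let $\delta=h(\theta)/2$. Then
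\[
\log\bE^{\omega,\theta}e^{\pm\delta(X_N-uN)}\leq|Y_N(\theta\pm\delta)|+|Y_N(\theta)|+NJ_\theta(\delta).
\]
Since $h(\theta\pm\delta)\geq\delta$, the right side has mean at most $C/\delta$. Jensen's inequality gives
\[
\E\,\bE^{\omega,\theta}|X_N-uN|\leq Ch(\theta)^{-2}.
\]
With \eqref{eq:h3}, this proves the upper bounds in \eqref{eq:chi} and \eqref{eq:xi}.

\smallskip
\noindent{\bf Step 3: lower bound on the variance near good tilts.} Let $K$ be a large constant chosen below, and let $\Theta_0$ be the middle third of $\Theta$. For $\theta\in\Theta_0$, let $\theta^\circ$ minimize $h(\theta')+|\theta'-\theta|/K$ over $\theta'\in\Theta$, and put $h^\circ=h(\theta^\circ)$. Then
\begin{equation}\label{eq:contact}
h^\circ+\frac{|\theta-\theta^\circ|}K\leq h(\theta),\qquad h(\theta')\geq h^\circ-\frac{|\theta'-\theta^\circ|}K\quad(\theta'\in\Theta).
\end{equation}
For large $N$, the interval $|\theta'-\theta^\circ|\leq Kh^\circ/2$ lies in $\Theta$, and $h\geq h^\circ/2$ on it. By \eqref{eq:Jnu} and \eqref{eq:h}, every interval of radius $h^\circ/4$ centered in it has $\nu$-measure at most $8/(N(h^\circ)^2)$.

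Let $I=[\theta^\circ-h^\circ/4,\theta^\circ+h^\circ/4]$. For $\theta''\in I$ we have $h(\theta'')\leq2h^\circ$. Hence for $2\leq r\leq K/4$,
\[
\frac1{2Nh^\circ}\leq J_{\theta''}(rh^\circ)\leq\frac{40\,r^2}{Nh^\circ}.
\]
Apply \eqref{eq:pos} at $\theta''$ with $n=sh^\circ$, where $s\geq2/c_1$ and $K=8C_1s$. We may assume $c_1\leq1$. This gives
\[
\log\E e^{nY}\geq\frac s4-C\log\big(2+40C_1^2s^3\big),\qquad \log\E e^{2nY}\leq320\,C_1^2s^3 .
\]
Fix $s$, and with it $K$, so large that the first bound is at least $2$. The Paley-Zygmund inequality then gives $\P(Y\geq1/n)\geq c$. Also $\E Y\leq0$, because $\E\log Z_N\leq N\Gamma(m,\theta'')/m$ for every small $m>0$. Therefore
\begin{equation}\label{eq:good}
\big(\Var Y_N(\theta'')\big)^{3/2}\geq c\,(h^\circ)^{-3},\qquad\theta''\in I .
\end{equation}

\smallskip
\noindent{\bf Step 4: summation.} On $I$ we have $h(\theta'')\asymp h^\circ$. By \eqref{eq:contact} and \eqref{eq:good}, for every $\theta\in\Theta_0$,
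\[
h(\theta)^{-3}\leq\frac{C}{(h^\circ+|\theta-\theta^\circ|)^{3}}\leq C\int_\Theta\big(\Var Y_N(\theta'')\big)^{3/2}\frac{h(\theta'')^2}{(h(\theta'')+|\theta-\theta''|)^3}\,d\theta'' .
\]
The fraction in the last integral has integral $1$ over $\theta\in\R$. Integrating over $\Theta_0$ and using \eqref{eq:h3} gives $\int_\Theta(\Var Y)^{3/2}d\theta\geq cN$. With the first inequality of \eqref{eq:Y3}, this completes \eqref{eq:chi}.

\smallskip
\noindent{\bf Step 5: lower bound on the wandering.} Let $\gamma(k)=\Cov(F(0),F(k))$. Letting $a=b\to0$ in Lemma~\ref{l:spread} gives
\begin{equation}\label{eq:cov}
0\leq\gamma(k)-\gamma(k+1)\leq C\,\E\pi_k,\qquad k\geq1 .
\end{equation}
Moreover $0\leq\gamma(0)-\gamma(1)\leq C$, and $\gamma(k)\to0$ because the environment is mixing under horizontal shifts. In the coupling used for Lemma~\ref{l:meet}, walks that meet have $X_N=X'_N$. Then $X_N-uN\geq k/2$ or $X_N'-k-uN\leq-k/2$. Summing over $k$,
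\[
\Var Y\leq C\Big(1+\sum_{k\geq1}\E\pi_k\Big)\leq C\big(1+2\,\E\,\bE^{\omega,\theta}|X_N-uN|\big).
\]
The lower bound in \eqref{eq:xi} now follows from \eqref{eq:chi}.
\end{proof}

\subsection{Proofs of Lemmas~\ref{l:fin} and \ref{l:strict}}

\begin{proof}[Proof of Lemma~\ref{l:fin}]
The constant $C_1$ is taken larger than each of the finitely many constants that multiply $n$ inside $J_\theta$ below. Let $u$ be a subgradient of $\Lambda$ at $\theta$. Then $\Lambda(\theta+h)\leq\Lambda(\theta)+uh+J_\theta(|h|)$, so \eqref{eq:main} and Lemma~\ref{l:elem} give, for small $m>0$ and small $|\delta|$,
\begin{equation}\label{eq:nbr}
\log\E Z_N(\theta+\delta)^m\leq mN\big(\Lambda(\theta)+u\delta+J_\theta(|\delta|+C_0m)\big).
\end{equation}
The case $\delta=0$ is the upper bound in \eqref{eq:pos}.

\smallskip
\noindent{\bf Step 1: increments.} There is $C_2$ such that
\begin{equation}\label{eq:subg}
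\E e^{s(F(x)-F(y))}\leq e^{C_2s^2|x-y|}\qquad\text{for all }s\in\R,\ x,y\in\Z .
\end{equation}
For $|x-y|=1$ this is Hoeffding's lemma, since the increment is bounded and centered. For small $|s|$ it extends to all distances by Lemma~\ref{l:spread} with $b=-a$. For the remaining $s$ it follows from $|F(x)-F(y)|\leq|x-y|\log(1/\kappa)$.

Let $L=\lceil n^{-2}\rceil$. By \eqref{eq:subg} and Dudley's chaining bound \cite[Theorem 8.1.6]{Ver}, the variable $L^{-1/2}\max_{0\leq x<L}|F(x)-F(0)|$ has uniformly sub-Gaussian tails. The Cauchy-Schwarz inequality then gives
\begin{equation}\label{eq:max}
\E\max_{0\leq x<L}Z(x)^n\leq C\big(\E Z(0)^{2n}\big)^{1/2}.
\end{equation}

\smallskip
\noindent{\bf Step 2: the lower bound in \eqref{eq:pos}.} For $j\geq0$ let
\[
W_j=\max_{0\leq x<L}\bE^\omega_{(x,0)}\big[e^{\theta(X_N-x)};\ jL\leq X_N<(j+1)L\big].
\]
Decompose $Z_{mN}(\theta)$ according to the intervals of length $L$ that contain $X_N,X_{2N},\ldots,X_{mN}$. Subadditivity of the $n$-th power and independence of the rows give $\E Z_{mN}^n\leq(\sum_j\E W_j^n)^m$. Hence
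\[
e^{N\Gamma(n,\theta)}\leq\sum_j\E W_j^n .
\]
By \eqref{eq:max}, every term is at most $C(\E Z_N(\theta)^{2n})^{1/2}$. We can also replace the tilt by $\theta\pm n$ at the price of a factor $e^{\mp njL+nL}$ in $W_j$. Then \eqref{eq:max} and \eqref{eq:nbr} give
\[
\E W_j^n\leq C\exp\big(nN\Lambda(\theta)+H-n^2|jL-uN|\big).
\]
Since $n^2L\geq1$, all but $C(1+H)$ of the terms together contribute at most $\frac12e^{nN\Lambda(\theta)}\leq\frac12e^{N\Gamma(n,\theta)}$. Therefore
\[
e^{N\Gamma(n,\theta)}\leq C(1+H)\big(\E Z_N(\theta)^{2n}\big)^{1/2}.
\]
By \eqref{eq:JG}, $\log\E e^{2nY}\geq nNJ_\theta(c_0n/2)-C\log(2+H)$. Replacing $n$ by $n/2$ gives the lower bound in \eqref{eq:pos} with $c_1=c_0/4$.

\smallskip
\noindent{\bf Step 3: negative moments.} Let $\ell=\log\E e^{-nY}$, which is finite since $Z_N\geq1$. Put $A=16C_2+8$ and $\delta=An$, and let $Z^\pm$ denote $Z$ at the tilts $\theta\pm\delta$.

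After two independent tilted walks meet, their continuations are i.i.d. So $e^{\delta(X_N-X_N')}$ has conditional mean at least $1$ given that they meet, and
\[
\pi_k\leq e^{-\delta k}\,\frac{Z^+(0)Z^-(k)}{Z(0)Z(k)} .
\]
We use $\pi_k\leq\pi_k^{n/4}$, H\"older's inequality with four equal exponents, and \eqref{eq:nbr}. With $R=H+\max\{\ell,0\}$ this gives
\begin{equation}\label{eq:pi2}
\E\pi_k\leq\exp\big(R/2-An^2k/4\big).
\end{equation}

Let $M(k)=\E e^{n(F(k)-F(0))}$ and $k_0=1+\lceil2R/(An^2)\rceil$. For $k\geq k_0$, Lemma~\ref{l:spread}, the Cauchy-Schwarz inequality, \eqref{eq:subg} and \eqref{eq:pi2} show that
\[
M(k+1)-M(k)\leq Cn^2\,e^{2C_2n^2k}\,e^{-An^2(k-k_0)/8}.
\]
Sum over $k\geq k_0$ and bound $M(k_0)$ by \eqref{eq:subg}. We obtain
\[
\lim_{k\to\infty}M(k)\leq Ce^{2C_2n^2k_0}\leq Ce^{R/2}.
\]
By mixing, the limit equals $\E e^{-nY}\,\E e^{nY}$. Step 2 gives $\log\E e^{nY}\geq-C(1+H)$, so
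\[
\ell\leq C(1+H)+\tfrac12\max\{\ell,0\}.
\]
This proves \eqref{eq:neg}, and \eqref{eq:pik} then follows from \eqref{eq:pi2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:strict}]
Suppose that $\Lambda$ is affine near $\theta$, and fix a small $n$. By Lemma~\ref{l:fin} with $H=0$, the moments $\E e^{\pm2nY_N(\theta)}$ are bounded in $N$. By the Cauchy-Schwarz inequality, $\E e^{n(F(k)-F(0))}$ is then bounded uniformly in $N$ and $k$.

On the other hand, $F(k)-F(0)$ is bounded for fixed $k$, and $\E e^{n(F(1)-F(0))}\geq1$. Lemma~\ref{l:spread} with $b=-a=n$ and Lemma~\ref{l:meet} therefore give
\[
\liminf_{N\to\infty}\E e^{n(F(k)-F(0))}\geq(1+cn^2)^{k-1}.
\]
This is a contradiction for large $k$.
\end{proof}

\section{A fixed tilt: convexity and the upper tail}

In this section we prove Theorem~\ref{t:fix}.

\begin{proof}[Proof of Theorem~\ref{t:fix}(i)]
We compare two estimates of $\sum_{k\in\Z}\gamma(k)$, where $\gamma$ is the covariance in \eqref{eq:cov}. Taking $n=h_N(\theta)/C_1$ in \eqref{eq:pik} gives
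\begin{equation}\label{eq:sumup}
\sum_{k\in\Z}\gamma(k)\leq C\Big(1+\sum_{k\geq1}k\,\E\pi_k\Big)\leq Ch_N(\theta)^{-4}.
\end{equation}

For a lower bound, note that $\Cov(F(0),p_z)\geq0$ by monotonicity, and let $\chi_t$ be the sum of these covariances over row $t$. Apply Bessel's inequality to $\sum_{x=1}^RF(x)$ and the orthogonal variables $p_z-\E p_z$. Dividing by $R$ and letting $R\to\infty$ gives
\[
\sum_{k\in\Z}\gamma(k)\geq\frac1{\Var p_z}\sum_{t<N}\chi_t^2\geq\frac1N\Big(\sum_{t<N}\chi_t\Big)^2 .
\]
Let $\mu(z)$ be the probability that the tilted walk from the origin visits $z$. Then
\[
\frac{\partial F(0)}{\partial p_z}=\mu(z)\,d_z,\qquad d_z=\frac{g(z+e_1)-g(z+e_2)}{g(z)} .
\]
This derivative changes by at most a factor $\kappa^{-1}$ as $p_z$ varies. Hence $\Cov(F(0),p_z)\geq c\,\E[\mu(z)d_z]$.

The tilted walk steps right with probability $\tilde p_z=p_z+p_zq_zd_z$. The relative entropy of this step with respect to the untilted step is at most $(\tilde p_z-p_z)^2/(p_zq_z)\leq d_z$. By the chain rule for relative entropy, and then by convexity of $\log Z_N$,
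\[
\sum_z\mu(z)d_z\geq\theta\,\bE^{\omega,\theta}X_N-\log Z_N(\theta)\geq\log Z_N(\theta)-2\log Z_N(\theta/2).
\]
The right side has mean $N(\Lambda(\theta)-2\Lambda(\theta/2))+O(\sqrt N)$. Since $Z_N(0)=1$, the function $\Lambda$ extends to a convex function on $[0,\theta_*)$ with $\Lambda(0)=0$. By Lemma~\ref{l:strict}, $\Lambda(\theta)-2\Lambda(\theta/2)$ is then bounded below on $\Theta$ by a positive constant. So $\sum_k\gamma(k)\geq cN$ for large $N$.

With \eqref{eq:sumup}, we conclude that $h_N(\theta)\leq CN^{-1/4}$. Given a small $h$, take $N=\lceil(C/h)^4\rceil$. Then $h\geq h_N(\theta)$, and \eqref{eq:h} gives $hJ_\theta(h)\geq1/N\geq ch^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fix}(ii)]
Here $J_\theta(h)\asymp h^2$, so \eqref{eq:pos} becomes
\begin{equation}\label{eq:n3}
cn^3N-C\leq\log\E e^{nY}\leq Cn^3N .
\end{equation}
Markov's inequality with $n$ a small multiple of $\sqrt x\,N^{-1/3}$ gives the upper bound in \eqref{eq:tail1}. When $n^3N$ is large, the Paley-Zygmund inequality applied to $e^{nY}$ gives
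\[
\P\big(Y\geq cn^2N/2\big)\geq e^{-C'n^3N}.
\]
Taking $n$ to be a large multiple of $\sqrt x\,N^{-1/3}$ gives the lower bound.

For \eqref{eq:tail2}, let $r_N(y)=\E\,\bP^\omega(X_N\geq y)^n$. The Markov property and monotonicity give $r_{N+N'}(y+y')\geq r_N(y)r_{N'}(y')$ for integers $y,y'\geq0$, and $r_N(y)\geq\kappa^{y}$. So for $w\geq0$ the limit
\[
\rho(w)=\lim_{N\to\infty}\frac1N\log r_N(\lceil wN\rceil)=\sup_N\frac1N\log r_N(\lceil wN\rceil)
\]
exists and is a finite, nonincreasing, concave function of $w$. Let $G(\theta')=\sup_{w\geq0}(\rho(w)+n\theta'w)$. For $\theta''<\theta'$ near $\theta$ we have
\[
e^{n\theta'y}r_N(y)\leq\E Z_N(\theta')^n,\qquad \E Z_N(\theta'')^n\leq\sum_{y\geq0}e^{n\theta''y}r_N(y)\leq\frac{e^{NG(\theta')}}{1-e^{-n(\theta'-\theta'')}} .
\]
By continuity of $\Gamma$, it follows that $G(\theta')=\Gamma(n,\theta')$ near $\theta$. The function $\Lambda$ is nondecreasing and strictly convex, so $u>0$. Concave duality then gives $\rho(u)=\min_{\theta'\in\R}(G(\theta')-n\theta'u)$.

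By Theorem~\ref{t:mom} and the hypothesis, for $\theta'$ in a fixed neighborhood of $\theta$ and small $n$,
\[
\Gamma(n,\theta')-n\theta'u+n\I\asymp n\big((\theta'-\theta)^2+n^2\big).
\]
For small $n$ this is larger at the ends of the neighborhood than at $\theta$, so by convexity the minimum is attained inside. Hence $\rho(u)+n\I\asymp n^3$.

Thus \eqref{eq:n3} holds with $\log\bP^\omega(X_N\geq uN)+N\I$ in place of $Y$, for $N\geq N_0(n)$. The Markov and Paley-Zygmund inequalities with $n$ of order $\sqrt\eps$ now give \eqref{eq:tail2}.
\end{proof}

\appendix

\section{Elementary properties of the moment generating function}

\begin{lem}\label{l:elem}
(i) For a nondecreasing function $f\geq0$, the expectation $\bE^\omega_{(x,t)}f(X_N)$ is nondecreasing in $x$ and in every $p_z$. For $0<\theta<\theta_*$, the relations \eqref{eq:g} hold almost surely.

(ii) On any compact set of tilts in $(0,\theta_*)$ there is $m_0\in(0,1)$ such that, for $0<n\leq m_0$, we have $\E(p_ze^\theta)^n<1$, the limit $\Gamma(n,\theta)$ exists, and
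\[
\E Z_N(\theta)^n\leq e^{N\Gamma(n,\theta)}<\infty\qquad\text{for all }N .
\]
The function $\Gamma(n,\cdot)$ is convex. As $n\downarrow0$, the functions $\Gamma(n,\cdot)/n$ decrease locally uniformly to a convex function.
\end{lem}

\begin{proof}
We begin with (ii). Let $\bar\theta<\theta_*$ be the largest tilt considered. The function $n\mapsto\E(p_ze^{\bar\theta})^n$ equals $1$ at $n=0$ and has derivative $\bar\theta-\theta_*<0$ there, which gives $m_0$. The walk makes exactly $j$ right steps in a row with probability at most the product of $j$ consecutive weights. Subadditivity of the $n$-th power and independence of the rows therefore give
\[
\E Z_N(\theta)^n\leq\Big(\sum_{j\geq0}\big(\E(p_ze^\theta)^n\big)^j\Big)^N .
\]
Next, $Z_{N+N'}/Z_N$ is a convex combination of copies of $Z_{N'}$, with coefficients that are independent of these copies. By concavity, $\E Z_{N+N'}^n\geq\E Z_N^n\,\E Z_{N'}^n$. Fekete's lemma gives $\Gamma=\sup_NN^{-1}\log\E Z_N^n$. H\"older's inequality shows that $\Gamma$ is convex in $\theta$ and that $\Gamma/n$ is nondecreasing in $n$. As $\Gamma\geq0$, the limit as $n\downarrow0$ is finite. Pointwise convergence of convex functions on an open interval is locally uniform.

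For (i), attach an independent uniform variable $U_z$ to each site, and let every walk step right from $z$ exactly when $U_z\leq p_z$. In each row, the column at which the walk leaves is nondecreasing in the column at which it enters and in the weights. This proves the monotonicity. By (ii), $g$ is almost surely finite. The identity in \eqref{eq:g} is the Markov property, and it implies $g(z)\geq\kappa g(z+e_1)$. Together with $g(z)\leq g(z+e_1)$, it also implies $g(z+e_2)\leq g(z)$.
\end{proof}

\end{document}
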